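\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}
\def\R{{\mathbb R}}
\DeclareMathOperator{\Int}{int}

\title{Oka structures on exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We show that every almost complex structure on an open
$4$-manifold without $3$-handles is homotopic to an Oka structure. In
particular, uncountably many exotic $\R^4$'s are Oka surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Every almost complex structure on an open $4$-manifold is homotopic to an
integrable one~\cite{Gr1}. Stein structures are much rarer. A Stein surface is
built from handles of index at most two, and even this is not sufficient:
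$S^2\times\R^2$ has no Stein structure~\cite{LM}. Nevertheless, Gompf found Stein
structures on uncountably many exotic $\R^4$'s~\cite{Go}. Far less is known about
the dual class of Oka manifolds. A complex manifold $Y$ is \emph{Oka} if every
holomorphic map from a neighbourhood of a compact convex set in $\C^m$ to $Y$ is a
uniform limit, on that set, of entire maps $\C^m\to Y$. Gromov asked whether every
finite complex is homotopy equivalent to such a
manifold~\cite[0.7.B$''$]{Gr2}, and Guo, Kusakabe and Wang recently proved that it
is~\cite{GKW}. Their realization of a $2$-complex has complex dimension five. This
leaves the smooth form of the question in real dimension four, where the basic
test case is whether an exotic $\R^4$ can be Oka. We know of no earlier example.
Here we solve the smooth problem for all $4$-manifolds that satisfy the handle
condition for Stein surfaces.

\begin{theorem} \label{mainthm}
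Let $M$ be a connected open $4$-manifold with a proper Morse function
$M\to[0,\infty)$ whose critical points have index at most two. Then every almost
complex structure on $M$ is homotopic to an integrable one which makes $M$ an Oka
manifold.
\end{theorem}

Such a manifold is homotopy equivalent to a $2$-complex, so it has almost complex
structures as soon as it is orientable. Theorem~\ref{mainthm} is an Oka analogue
of Eliashberg's existence theorem for Stein structures~\cite{E}, in the dimension
where that theorem fails. It applies to every Stein surface, and thus to Gompf's
examples.

\begin{corollary}
Every Stein surface is diffeomorphic to an Oka surface. In particular, there are
uncountably many pairwise non-diffeomorphic Oka surfaces homeomorphic to $\R^4$.
\end{corollary}

We do not treat manifolds that require $3$-handles, and we do not decide whether
an exotic $\R^4$ can be Stein and Oka at the same time.

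The starting point is the construction of knotted holomorphic discs by Baader,
Kutzschebauch and Wold~\cite{BKW}. It uses a Fatou-Bieberbach domain, that is, a
proper subdomain of $\C^2$ biholomorphic to $\C^2$, which meets a slab only in a
tube~\cite{Gl}. All the topology is placed in the tube. The rest of the domain is
attached along the end of the tube and leaves that topology intact. We thread such
tubes through the handles of $M$. For a $2$-handle, the rest of the domain is
mapped into the part of $M$ that has already been made Oka. For a $1$-handle, it
is left free and only adds a collar. Throughout, the boundary is kept strictly
pseudoconcave, so that the Oka property spreads up to it. Attaching holomorphic
$2$-handles to a pseudoconcave boundary is an idea of Kasuya and
Zuddas~\cite{KZ}. To recognize Oka manifolds we rely on a criterion from a recent
preprint of An, Du, Guo, Wang and Xie~\cite{ADGWX}.

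Section~2 contains the analytic part of the argument. In Section~3 we attach tubes
to pseudoconcave boundaries, and in Section~4 we deduce Theorem~\ref{mainthm}.

\section{Fatou-Bieberbach domains}

We write $\Delta$ for the open unit disc. The following is part of the main result
of~\cite{Gl}; see also \cite[Theorem~2]{BKW}.

\begin{theorem}[Globevnik \cite{Gl}] \label{globevnik}
There is a Fatou-Bieberbach domain $\Omega$ contained in
$\{(z,w)\in\C^2: |z|<\max\{2,|w|\}\}$.
\end{theorem}

A complex manifold $Y$ of dimension $m$ is \emph{strongly dominable} if for every
$p\in Y$ there is a holomorphic map $f:\C^m\to Y$ with $f(0)=p$ and $df_0$
invertible. Manifolds may be disconnected.

\begin{theorem}[An, Du, Guo, Wang, Xie {\cite[Theorem~1.3]{ADGWX}}] \label{dom}
A complex manifold is Oka if and only if it is strongly dominable.
\end{theorem}

It follows that a union of Oka open sets is Oka, and so is the image of an Oka
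manifold under a local biholomorphism. We also use two standard facts.

\smallskip
\begin{enumerate}
\item[(A)] Let $g$ be a continuous map from a Stein manifold $S$ to an Oka
manifold, holomorphic near a compact holomorphically convex set. Then $g$ is a
uniform limit, on that set, of holomorphic maps defined on
$S$~\cite[Theorem~5.4.4]{F1}.
\item[(B)] A Stein submanifold of a complex manifold has a neighbourhood
biholomorphic to a neighbourhood of the zero section in its normal bundle. For the
graph of a holomorphic map, the biholomorphism can be chosen fibre
preserving~\cite[Sections~3.1 and~3.3]{F1}. Over a disc, an annulus or a bidisc,
the bundle is trivial.
\end{enumerate}

\smallskip
Our first Oka surfaces are thin horns around a line. For Oka domains of a similar
kind, and their relation to Fatou-Bieberbach domains, see~\cite{Ku} and~\cite{FW}.

\begin{lemma} \label{horn}
For every $r>0$, the horn
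$$H_r=\{(\zeta,\eta)\in\C^2:|\eta|^2<r(1+|\zeta|^2)\}$$
is a union of Fatou-Bieberbach domains. In particular, it is Oka.
\end{lemma}

\begin{proof} Given $p=(\zeta_0,\eta_0)\in H_r$, put
$(a,b)=\eta_0(\overline{\zeta_0},1)/(1+|\zeta_0|^2)$. The line $\eta=a\zeta+b$
passes through $p$, and $|a|^2+|b|^2<r$. Pick $(z_0,w_0)\in\Omega$ and, for
$\delta>0$, consider the affine automorphism
$$\zeta=\zeta_0+w-w_0,\qquad \eta=a\zeta+b+\delta(z-z_0).$$
It takes $(z_0,w_0)$ to $p$. By Theorem~\ref{globevnik}, there is a constant $C$
with $|z-z_0|\le C\sqrt{1+|\zeta|^2}$ on $\Omega$. Hence the image of $\Omega$
lies in $H_r$ as soon as $\sqrt{|a|^2+|b|^2}+\delta C<\sqrt r$.
\end{proof}

In the next two lemmas, $Y$ is a complex surface with a complete Riemannian
metric, and $U\subset Y$ is an Oka open set. We put
$P(a,b)=\{|z|\le a,\ |w|\le b\}$. A map is called holomorphic on a closed set if
it is holomorphic on a neighbourhood. The first lemma is a variant of
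\cite[Theorem~1.3]{F2}, proved by the usual gluing of sprays.

\begin{lemma} \label{extend}
Let $f:P(a,b)\to Y$ be holomorphic, with $f(z,w)\in U$ for $|w|=b$. Then $f$ is a
uniform limit on $P(a,b)$ of holomorphic maps $f':\{|z|\le a\}\times\C\to Y$ with
$f'(z,w)\in U$ for $|w|\ge b$.
\end{lemma}

\begin{proof} Choose $a_1>a$ and $0<b_0<b<b_1$ such that $f$ is holomorphic on
$A=P(a_1,b_1)$ and maps $A_0=A\cap\{|w|\ge b_0\}$ into $U$. Let $\B$ be the closed
unit ball in $\C^2$. By (B), there is a holomorphic map $s:A\times\B\to Y$ such
that $s(x,0)=f(x)$ and each $s(x,\cdot)$ is injective. After rescaling the second
variable, $s(A_0\times\B)\subset U$.

The set $A_0\times\B$ is holomorphically convex in $S=\C\times\C^*\times\C^2$, and
$S$ retracts onto arbitrarily small neighbourhoods of it. By (A), we can
approximate $s$ on $A_0\times\B$ by a holomorphic map $\sigma:S\to U$. Then
$$\sigma(x,t)=s(x,t+g(x,t)),\qquad x\in A_0,\ |t|\le\tfrac12,$$
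where $g$ is holomorphic and as small as we wish.

Consider the Banach space of continuous maps $u:A_0\to\C^2$ that are holomorphic
in the interior. The Laurent expansion in $w$ gives $u=u_++u_-$, with $u_+$
defined on $A$ and $u_-$ on $\{|z|\le a_1,\ |w|\ge b_0\}$. Both are bounded by
$\kappa\|u\|$, for a constant $\kappa\ge1$. If $g$ is small enough, the Cauchy
estimates show that $u\mapsto g(\cdot,-u_-)$ is a contraction of the ball
$\|u\|\le1/(4\kappa)$. Its fixed point satisfies $\|u\|\le\sup|g|$ and
$u_+=-u_-+g(\cdot,-u_-)$. Therefore the formulas
$$f'(x)=s(x,u_+(x))\quad(|w|<b_1),\qquad
f'(x)=\sigma(x,-u_-(x))\quad(|w|>b_0)$$
agree on their overlap and define a holomorphic map on $\{|z|<a_1\}\times\C$. The
first shows that $f'$ is close to $f$, and the second that $f'(z,w)\in U$ for
$|w|>b_0$.
\end{proof}

We now combine Lemma~\ref{extend} with the alternating shears that are used to
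shape Fatou-Bieberbach domains in~\cite{St} and~\cite{Gl}. The effect is to extend
a map from a tube to a whole copy of $\C^2$.

\begin{lemma} \label{discs}
Let $f:P(a,b)\to Y$ be a holomorphic embedding, with $f(z,w)\in U$ for $|w|=b$.
Then $U\cup f(\Int P(a,b))$ is Oka.
\end{lemma}

\begin{proof} We first show that any holomorphic map $f$ as in
Lemma~\ref{extend} can be approximated by entire maps $\C^2\to Y$ on a given
compact set $Q\subset\Int P(a,b)$. Let $R>\max\{a,b\}$, and choose $\rho<a$ with
$Q\subset\{|z|<\rho\}$. For large $k$, the shear
$$\tau(z,w)=(z,w+(z/\rho)^k)$$
is close to the identity on $Q$, and $(a/\rho)^k>R+b$. Let $f'$ be given by
Lemma~\ref{extend}. Then $f'\circ\tau$ is holomorphic on $P(a,R)$ and close to $f$
on $Q$. It maps the face $\{|z|=a\}$ of this bidisc into $U$, since
$|w+(z/\rho)^k|>b$ there. So we can apply Lemma~\ref{extend} to $f'\circ\tau$,
with the variables exchanged. We obtain a holomorphic map $f_1:P(R,R)\to Y$, close
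to $f$ on $Q$, which takes the face $\{|z|=R\}$ into $U$.

Up to exchanging the variables, $f_1$ satisfies the same hypothesis as $f$.
Repeating the step gives maps $f_j$ on $P(R_j,R_j)$, where $R_j\to\infty$, with
$f_{j+1}$ as close to $f_j$ on $P(R_j-1,R_j-1)$ as we wish. If the errors are
small and summable, the $f_j$ converge to an entire map which is close to $f$ on
$Q$.

Now let $f$ be an embedding, $Y'=U\cup f(\Int P(a,b))$, and $x\in\Int P(a,b)$.
Apply the above to the target $Y'$ and to a slightly smaller bidisc that contains
$x$ in its interior. An entire map $\C^2\to Y'$ which is close enough to $f$ near
$x$ takes the value $f(x)$ at a point where its differential is invertible. The
points of $U$ are already dominated within $U$. Thus $Y'$ is strongly dominable,
and Theorem~\ref{dom} applies.
\end{proof}

Lemma~\ref{discs} lets the Oka property spread towards a pseudoconcave boundary.

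\begin{lemma} \label{sweep}
Let $X$ be a compact smoothly bounded domain in a complex surface $N$, and let
$F\subset N$ be a closed complex curve. Let $E\subset\Int X$ be an open set such
that $E\setminus F$ is Oka. Suppose that there is a smooth strictly
plurisubharmonic function $\psi$ near $X\setminus E$ which vanishes on
$\partial X$ and is positive on $\Int X\setminus E$. Then $\Int X\setminus F$ is
Oka.
\end{lemma}

\begin{proof} Let $U$ be the union of all Oka open subsets of
$Y=\Int X\setminus F$. It is Oka and contains $E\setminus F$. Suppose that
$Z=Y\setminus U$ is not empty. Its closure $\overline Z$ in $N$ is a compact
subset of $X\setminus E$, contained in $Z\cup\partial X\cup F$.

Let $s$ be a section of a Hermitian holomorphic line bundle on $N$ with zero set
$F$ and with $\|s\|\le1$ on $X$. For small $\lambda>0$, the function
$u=\psi+\lambda\log\|s\|$ is strictly plurisubharmonic near every point of $Z$,
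and positive at some point of $Z$. It is at most $0$ on $\partial X$ and equals
$-\infty$ on $F$. So it attains its maximum over $\overline Z$ at a point
$p\in Z$.

In local coordinates centred at $p$, we have
$$u(x)=u(p)+\operatorname{Re}q(x)+h(x)+o(|x|^2),$$
where $q$ is a holomorphic polynomial of degree at most two, $q(0)=0$, and $h$ is
a positive definite Hermitian form. The zero set of $q$ contains a smooth complex
curve through $p$. This is clear if $dq_0\neq0$; otherwise $q$ is a quadratic form
and vanishes on a line. Near $p$, we have $u>u(p)$ on this curve minus $p$. Hence
a small closed disc around $p$ in the curve has its boundary in $U$. Thickening it
to a bidisc in $Y$, we get $p\in U$ from Lemma~\ref{discs}, a contradiction.
\end{proof}

\section{Concave surfaces}

By a \emph{model} we mean a triple $(N,X,F)$, where $N$ is a complex surface and

\smallskip
\begin{enumerate}
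\item[(i)] $X=\{\varphi\ge0\}\subset N$ is a compact domain with real analytic
boundary, where $\varphi$ is a smooth function that is strictly plurisubharmonic
and has no critical points near $\partial X=\{\varphi=0\}$;
\item[(ii)] $F\subset N$ is a closed smooth complex curve, transverse to
$\partial X$, and $F\cap X$ is a non-empty finite disjoint union of closed discs;
\item[(iii)] $\Int X\setminus F$ is Oka.
\end{enumerate}

\smallskip
\noindent
Removing from $X$ an open tubular neighbourhood of $F\cap X$, and rounding
corners, we get a compact $4$-manifold $K$. We call it an \emph{exterior} of the
model.

The first model lies in $\CP^2$. We use homogeneous coordinates $[\zeta:\eta:t]$
and identify $\C^2$ with $\{t=1\}$. Put
$$\ell=\{\eta=0\},\qquad L=\{t=0\},\qquad \{\infty\}=\ell\cap L,\qquad
n=\frac{|\eta|^2}{|\zeta|^2+|t|^2}.$$
Away from $[0:1:0]$, the projection $\pi[\zeta:\eta:t]=[\zeta:0:t]$ is a line
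bundle over $\ell$. The function $n$ is a squared Hermitian norm on this bundle,
and $L$ is the fibre over $\infty$. Moreover, $1/n$ is strictly plurisubharmonic on
$\CP^2\setminus\ell$, and $\{n<r\}\setminus L=H_r$. By Lemma~\ref{horn}, the triple
$(\CP^2,\{n\le1\},L)$ is a model. Its exterior is a disc bundle over a disc, that
is, a $4$-ball.

All further models are obtained by attaching tubes around pieces of $\ell$. Let
$(N,X,F)$ be a model with exterior $K$. Let $\Sigma\subset\ell$ be a compact set
with smooth boundary $\partial\Sigma\subset\C^2$, and let $\iota$ be a holomorphic
embedding of a neighbourhood $W\subset\C^2$ of $\partial\Sigma$ into
$N\setminus F$. We assume that
$$\Sigma\cap W=\ell\cap\{\varphi\circ\iota\le0\},$$
and that $\varphi\circ\iota|_\ell$ has no critical points on $\partial\Sigma$. We
consider two cases.

\smallskip
\begin{enumerate}
\item[(a)] $\Sigma$ is a finite, possibly empty, disjoint union of round discs in
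$\ell\setminus\{\infty\}$. We put $\Sigma_0=\Sigma$.
\item[(b)] $\infty\in\Sigma$, and $\iota$ extends to a holomorphic embedding of a
neighbourhood of $\overline{\ell\setminus\Sigma}$ into $N\setminus F$ which maps
$\ell\setminus\Sigma$ into $\Int X$. We let $\Sigma_0$ be $\Sigma$ minus a small
open disc around $\infty$.
\end{enumerate}

\begin{lemma} \label{tubes}
In both cases there is a model $(N',X',F')$ such that $N'$ contains a
neighbourhood of $X$ in $N$, $X\subset\Int X'$ and $F'\cap X=F\cap X$. Its
exterior $K'$, taken with respect to any sufficiently thin tubular neighbourhood,
is obtained from $K$ by adding a collar and attaching
$\Sigma_0\times\overline\Delta$ along $\partial\Sigma\times\overline\Delta$. If
$\iota(\partial\Sigma)\subset\partial K$, then this is the attaching link, and its
framing is given by $\partial/\partial\eta$.
\end{lemma}

\begin{proof} We begin with $N'$. Shrink $N$ and $W$, and choose $0<c<1/4$, so that
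the following holds. The set $\{|\varphi|\le4c\}$ is a compact collar of
$\partial X$, on which $\varphi$ is strictly plurisubharmonic and neither $\varphi$
nor $\varphi|_F$ has critical points. The set
$A=\ell\cap\{|\varphi\circ\iota|\le3c\}$ is a compact collar of $\partial\Sigma$ in
$\ell$, on which $\varphi\circ\iota$ has no critical points. Let $\Sigma^+$ be the
interior of $\Sigma\cup A$ in $\ell$.

Take a vector field on $A$ along which $\varphi\circ\iota$ has positive
derivative. Lift it to a vector field $v$ on $\pi^{-1}(A)$ with $v(n)=0$. For small
$r>0$, the compact tube $T=\pi^{-1}(A)\cap\{n\le r\}$ lies in $W$, and on $T$ we
have
$$|\varphi\circ\iota-\varphi\circ\iota\circ\pi|<c/2,\qquad
v(\varphi\circ\iota)>0.$$
Let $N'$ be obtained from the disjoint union of
$$N^-=\{\varphi>-2c\}\qquad\text{and}\qquad
V=\pi^{-1}(\Sigma^+)\cap\{n<r\}$$
by identifying $x\in V\cap T$ with $\iota(x)$ whenever $\iota(x)\in N^-$. The set
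of these points $x$ is open in $V$, since $\varphi\circ\iota<-2c$ over the part of
$\partial A$ that lies in $\Sigma$. The graph of the identification is closed in
$V\times N^-$, since $V\cap T$ is closed in $V$. So $N'$ is a Hausdorff complex
surface. The curve $F'=(F\cap N^-)\cup(L\cap V)$ is closed in $N'$ and avoids the
overlap $N^-\cap V$.

Next we define $X'$. Consider the functions
$$\varphi_1=\varphi+c\quad\text{on }N^-,\qquad
\varphi_2=\frac{r}{4n}-1\quad\text{on }V\setminus\ell.$$
Where both are defined, their differentials are linearly independent, because
$v(\varphi_1)>0$, $v(\varphi_2)=0$ and $d\varphi_2\neq0$. The compact set
$$X''=\{\varphi\ge-c\}\cup(V\cap\{n\le r/4\})$$
is therefore a domain with a corner along $\{\varphi_1=\varphi_2=0\}$. The flow of
$v$ shows that $X''$ is obtained from $X$ by adding a collar and attaching the
normal disc bundle of $\Sigma$ by means of $\iota$. The curve $F'\cap X''$ consists
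of the discs $F\cap X$, extended through the collar, and in case (b) of the fibre
over $\infty$.

We round the corner with a regularized maximum $m(s,t)$. This is a smooth convex
function, non-decreasing in each variable, with $m_s+m_t=1$ and
$0\le m-\max\le c/4$, and equal to $\max$ for $|s-t|\ge c/4$. Let $G$ be the open
set of points of $N'\setminus(\{\varphi\ge c\}\cup\Sigma^+)$ at which at least one
of $\varphi_1,\varphi_2$ is defined and greater than $-c/2$. On $G$, put
$\psi=m(\varphi_1,\varphi_2)$ where both functions are defined. Elsewhere let
$\psi$ be the one that is defined. At a point of $G$ where $\varphi_1$ ceases to be
defined, it tends to $-c$; at a point of $G$ where $\varphi_2$ ceases to be
defined, it tends to $-3/4$. In both cases the other function exceeds $-c/2$. Hence
$\psi$ is smooth and strictly plurisubharmonic on $G$. It has no critical points
on $\{\psi=0\}$, as $d\psi$ is a convex combination of $d\varphi_1$ and
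$d\varphi_2$. Thus
$$X'=\{\varphi\ge c\}\cup\Sigma^+\cup\{\psi\ge0\}$$
is a compact domain with smooth strictly pseudoconcave boundary. It is $X''$ with
the corner rounded, and it agrees with $X''$ near $F'$. This gives (ii) and the
description of $K'$.

It remains to prove (iii). In case (a), enlarge each disc of $\Sigma$ slightly and
multiply it by a small disc in the $\eta$-direction. We get closed bidiscs in
$\Int X'\setminus F'$, and their faces over the boundaries of the enlarged discs
lie in the Oka set $\Int X\setminus F$. Let $E$ be the union of $\Int X$ and the
interiors of these bidiscs. By Lemma~\ref{discs}, $E\setminus F'$ is Oka.

In case (b), take $r'>0$ small. The inclusion over $\Sigma^+$ and the map $\iota$
over $\ell\setminus\Sigma$ fit together to a local biholomorphism
$\{n<r'\}\to\Int X'$, under which the preimage of $F'$ is $L\cap\{n<r'\}$. Let $E$
be the union of $\Int X$ and the image of this map. Then $E\setminus F'$ is the
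union of $\Int X\setminus F$ and an image of the horn $H_{r'}$. By
Lemma~\ref{horn}, it is Oka.

In both cases $E$ is relatively compact in $\Int X'$ and contains
$\{\varphi\ge c\}\cup\Sigma^+$, so $X'\setminus E\subset G$. Finally, replace $\psi$
by a real analytic function which is $\mathcal C^2$-close to it near
$X'\setminus E$. This moves $\partial X'$ by a small isotopy, makes it real
analytic, and preserves everything proved so far. Now (i) holds, and (iii) follows
from Lemma~\ref{sweep}.
\end{proof}

\section{Handles}

Let $M$ be as in Theorem~\ref{mainthm}, oriented by an almost complex structure
$J_0$. After cancelling superfluous $0$-handles against $1$-handles, we can write
$M$ as a union of compact submanifolds $M_0\subset M_1\subset\cdots$. Here $M_0$ is
a $4$-ball, and $M_{j+1}$ is obtained from $M_j$ by adding a collar and at most one
handle, of index one or two. All the boundaries $\partial M_j$ are connected.

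We will construct models $(N_j,X_j,F_j)$ with exteriors $K_j$, each obtained from
the previous one by one or two applications of Lemma~\ref{tubes}. At the same time
we construct orientation preserving diffeomorphisms $h_j:K_j\to M_j$, and
homotopies over $M_j$ from the transported complex structure $J$ to $J_0$. Each
diffeomorphism and each homotopy will extend the previous one.

This will prove the theorem. Indeed,
$$Y=\bigcup_j\,(\Int X_j\setminus F_j)$$
is an increasing union of Oka surfaces, hence Oka. If the tubular neighbourhoods
are chosen to shrink to the curves $F_j$, then the $K_j$ exhaust $Y$. The $h_j$
then define a diffeomorphism $Y\to M$ which takes the complex structure of $Y$ to
one homotopic to $J_0$.

We start with $(\CP^2,\{n\le1\},L)$. A collar is added by Lemma~\ref{tubes} with
$\Sigma=\emptyset$. The almost complex structures inducing the given orientation
are the sections of a bundle whose fibre is homotopy equivalent to $S^2$. So the
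required homotopy exists over $M_0$, and it extends over collars and $1$-handles.
In what follows, $(N,X,F)$ is the current model and $K$ is its exterior.

\subsection*{Handles of index one}
Let $D$ be a component of $F\cap X$. By (B), there is a holomorphic embedding
$\Theta:\Delta\times\Delta\to N$ with $\Theta^{-1}(F)=\Delta\times\{0\}$ and
$\Theta(\Delta\times\{0\})\cap X=D$. After rescaling the first variable, we may
assume that the same holds on a neighbourhood of the closed bidisc. Choose distinct
small numbers $c_1,c_2\neq0$. By transversality, the sets
$$d_i=\{\zeta\in\Delta:\Theta(\zeta,c_i)\in X\},\qquad i=1,2,$$
are smoothly bounded closed discs. Put $\zeta_1=-2$ and $\zeta_2=2$, let $\Sigma$
be the complement in $\ell$ of the interiors of the discs $\zeta_i+d_i$, and define
$$\iota(\zeta,\eta)=\Theta(\zeta-\zeta_i,\eta+c_i)\qquad\text{near }
(\zeta_i+d_i)\times\{0\}.$$
We are in case (b) of Lemma~\ref{tubes}. The surface $\Sigma_0$ is a pair of pants,
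attached along two of its three boundary circles. Relative to these two circles,
it consists of collars and one band. Hence $K'$ is obtained from $K$ by adding a
collar and one $1$-handle. Since $\partial K$ is connected, there is only one way,
up to isotopy, of attaching a $1$-handle with orientable result. So the
diffeomorphism extends.

\subsection*{Handles of index two}
Suppose we are given a framed link in $\partial K$. This boundary is the union of
a piece of $\partial X\setminus F$ and some solid tori, one for each disc of
$F\cap X$. By general position, we can isotope the link off the cores of the solid
tori, and then out of the solid tori.

The complex tangents to $\partial X$ form a cooriented contact structure $\xi$.
After a $\mathcal C^0$-small isotopy, the link is transverse to $\xi$, and we may
choose for each oriented component whether it is positively or negatively
transverse~\cite[Theorem~3.3.1]{Ge}. As $\partial X$ is real analytic, we can also
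make each component a real analytic embedding $\gamma:\{|\zeta|=1\}\to\partial X$.
It extends to a holomorphic embedding of a thin annulus. Transversality to $\xi$
means that $\varphi\circ\gamma$ has non-zero radial derivative on the unit circle.
Replacing $\zeta$ by $1/\zeta$ if necessary, we make this derivative positive. By
(B), $\gamma$ extends to a holomorphic embedding $\iota(\zeta,\eta)$ of a
neighbourhood of $\{|\zeta|=1\}\times\{0\}$ in $\C^2$. Substituting $\zeta^k\eta$
for $\eta$, with a suitable integer $k$, we obtain any prescribed framing.

We translate the unit discs belonging to the different components so that they are
disjoint, and apply case (a) of Lemma~\ref{tubes}. This attaches $2$-handles along
the given framed link, so the diffeomorphism extends. The cores of the new handles
are holomorphic discs. By choosing between positive and negative transversality,
we can prescribe the complex orientation of each core.

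\subsection*{The homotopy class}
The obstruction to extending the homotopy over a $2$-handle with oriented core is
an integer $o\in\pi_2(S^2)$. Up to a universal sign, $2o$ is the difference of the
first Chern numbers of $J$ and $J_0$ on the core. These numbers are taken relative
to trivializations of the two determinant bundles near the attaching circle that
correspond under the given homotopy.

Let us see how $o$ depends on the transverse knot $\gamma$, when the core has its
complex orientation. Fix a trivialization of $\xi$ over a solid torus around
$\gamma$ in $\partial X$. Together with a vector field tangent to $\partial X$ and
transverse to $\xi$, it trivializes $\det TN$ there. The frame
$\partial/\partial\zeta\wedge\partial/\partial\eta$ extends over the handle. Along
$\gamma$, the vector $i\zeta\,\partial/\partial\zeta$ is tangent to the knot and
$\partial/\partial\eta$ gives the framing. So, up to a universal sign and a
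universal additive constant, the Chern number of $J$ is the number of turns that
the framing makes relative to the trivialization of $\xi$.

Now stabilize $\gamma$ inside the solid torus~\cite[Section~2.8]{Et}. This local
modification preserves the smooth knot type and the sign of transversality, and it
lowers the self-linking number by two. If the framing is carried along by the
smooth isotopy, the number of turns therefore changes by two, in a direction that
does not depend on $\gamma$. The Chern number of $J_0$ is unaffected. Hence every
stabilization changes $o$ by the same number $\epsilon\in\{1,-1\}$.

To obtain changes of both signs, we cut the core of the $2$-handle of $M_{j+1}$
along an arc. This describes $M_{j+1}$ as $M_j$ with a collar, one $1$-handle and
two $2$-handles, whose cores are the halves of the original core. Orient the halves
by an orientation of that core. We first attach the $1$-handle and extend the
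homotopy over it. Then we attach the two $2$-handles, in such a way that the
complex orientation agrees with the chosen one on the first core and is opposite to
it on the second. Let $o_1$ and $o_2$ be the obstructions on the two halves, for
the chosen orientations. The obstruction to extending the homotopy from $M_j$ to
$M_{j+1}$ is $o_1+o_2$. Stabilizing the first knot changes this sum by $\epsilon$,
and stabilizing the second changes it by $-\epsilon$. So we can make it vanish.
This completes the induction and the proof of Theorem~\ref{mainthm}. \qed

\begin{remark} As an illustration, let $C$ be a compact Riemann surface of genus
$g\ge2$. The product $C\times\C$ is not Oka, since its entire curves lie in the
fibres over $C$. As a smooth manifold it has one $0$-handle, $2g$ handles of index
one and one $2$-handle. Starting from the horn $H_1$, we attach $2g$ further horns,
each along two parallel discs, then one holomorphic disc, and then collars. The
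result is an Oka structure on $C\times\R^2$. With one more horn and one more disc,
we can make it homotopic to the product structure.
\end{remark}

\end{document}
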